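\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm,times}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\epsilon}
\newcommand{\f}{\varphi}
\newcommand{\n}{\nabla}
\newcommand{\ns}{\nabla^{\mathrm{s}}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A necessary and sufficient Onsager condition]{A necessary and sufficient Onsager condition in Besov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

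\begin{abstract}
We show that a divergence-free field $U\in C^{1/3}(\T^n)$, $n=2,3$, is the initial value of a weak solution of the Euler equation losing energy at a positive rate if and only if its absolute third order structure function satisfies $\liminf_{\ell\to0}S_3(\ell)/\ell>0$. The same criterion holds in the Onsager-critical Besov classes of every intermittency dimension. For an arbitrary $U\in L^2$ we prove that the optimal exponent of energy loss equals the exponent of approximation of $U$ by fields of bounded vorticity, provided in three dimensions that the latter is less than $2$. For the 3D Navier-Stokes equation we prove that a distributional solution with non-increasing energy is a Leray-Hopf solution if and only if at almost every time it has some positive Sobolev regularity and its high frequencies vanish in $B^{-1}_{\infty,\infty}$.
\end{abstract}

\maketitle

\section{Introduction}

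Much of what is known about ill-posedness of the Euler equation rests on specially designed initial data. Cheskidov and Shvydkoy \cite{cs} found a field whose forward energy transfer makes every weak solution discontinuous in $B^s_{r,\infty}$, and Bourgain and Li \cite{bl} later proved strong ill-posedness in borderline spaces. The same can be said about Onsager's conjecture. Solutions with more than one third of a derivative in $L^3$ conserve energy \cite{cet,ccfs}, and below this threshold there are solutions that do not \cite{isett,bdsv}, but their initial values are produced by the construction. This does not tell us whether a \emph{given} field can support an energy cascade. De Lellis and Sz\'ekelyhidi \cite{ds} asked for a characterization of the data that admit wild solutions, and for an estimate of the maximal dissipation rate possible for a given datum.

Wild data are known to be dense in $L^2$ \cite{sw,drs}. Dissipative solutions have been built from vortex sheets \cite{sz,ms}, power-law vortices \cite{mengual} and circular filaments \cite{ghm}, in each case by using the geometry of the singularity. Cheskidov, Zeng and Zhang \cite{czz} recently constructed a large class of such data, indexed by roughness and intermittency dimension. For general data, admissible solutions exist by \cite{exist}. Brenier \cite{brenier} introduced a dual variational formulation of the Cauchy problem, and the preprint \cite{converse}, which is the closest to our work, takes up both questions of \cite{ds} by means of a converse to the relative energy inequality.

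In this paper we find the order of the maximal energy loss from the Littlewood-Paley pieces of the datum alone. In the Onsager-critical case, Corollary~\ref{c-onsager} states that dissipation at a positive rate is possible exactly when $S_3(\ell)\gtrsim\ell$ for all small $\ell$. No geometric structure and no sign of the energy flux is required. For a field in $C^{1/3}$ the condition says that the energy above wavenumber $\la$ is comparable to $\la^{-2/3}$, which is Kolmogorov's spectrum. More generally, for a field that saturates the class $C^a$, Theorem~\ref{t-besov} shows that both the largest energy loss and the largest squared distance between two admissible solutions are of order $t^{2a/(1-a)}$. Here $0<a<1$ in two dimensions and $0<a<1/2$ in three. These are the laws suggested by the cascade heuristics of Kolmogorov and Lorenz \cite{frisch,lorenz}. Theorem~\ref{t-general} identifies the exponent of energy loss with no regularity assumption on the datum.

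The solutions come from a duality argument in the spirit of \cite{brenier,converse}, followed by convex integration. We claim no novelty for this principle, although we prove the version we need. What is new, to our knowledge, is the sharp lower bound for the dual problem. We use Kelvin's circulation theorem to show that a smooth approximate solution starting near a rough field must, on every time scale, either commit a large error or undergo a large deformation. These alternatives can be summed over scales without a logarithmic loss. As a result a single solution attains the optimal order at all small times.

In the second part of the paper we ask which fields permit an anomalous energy balance for the Navier-Stokes equation. Buckmaster and Vicol \cite{bv} constructed distributional solutions with arbitrary smooth energy profiles. Theorem~\ref{t-nse} shows that wherever the derivative of the energy exists and is anomalous, a solution with some Sobolev regularity must stay at a definite distance from smooth fields in $B^{-1}_{\infty,\infty}$, as does the datum of \cite{cs}. Unlike the criteria in \cite{cs-reg,galdi}, the regularity hypothesis concerns a single instant. It leads to a characterization of Leray-Hopf solutions in Corollary~\ref{c-leray}.

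Let us point out the limits of these results. Our Euler solutions have finite energy and no further regularity. We do not claim that they satisfy the local energy inequality or arise as inviscid limits. We also do not know the optimal range of exponents in three dimensions. We work on the torus throughout, since only high frequencies play a role.

We now fix the notation. The torus $\T^n$, $n\geq2$, carries the normalized Lebesgue measure, $|\cdot|_r$ is the $L^r$ norm, and $(\cdot,\cdot)$ is the $L^2$ product. We denote by $\cH$ the space of divergence-free fields in $L^2$, by $\PP$ the orthogonal projection onto $\cH$, and put $E(u)=\frac12|u|_2^2$. We write $\ns u=\frac12(\n u+\n u^T)$ and $\curl u=\n u-\n u^T$, and use the Euclidean norm on matrices. Let $\la_q=2^q$, and let $0\leq\chi\leq1$ be a smooth radial function equal to $1$ for $|\xi|\leq1/2$ and to $0$ for $|\xi|\geq1$. We set
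$$
u_{\leq q}=\sum_{k\in\mathbb{Z}^n}\chi(k/\la_{q+1})\hat u(k)e^{ik\cdot x},\qquad u_q=u_{\leq q}-u_{\leq q-1}\quad(q\geq0),
$$
so that $u_{-1}:=u_{\leq-1}$ is the mean of $u$. Then $u\in B^s_{r,\infty}$ means that $\la_q^s|u_q|_r$ is bounded. Finally, $[u]=\sum_{q\geq0}\la_q|u_q|_\infty$ is the seminorm of $B^1_{\infty,1}$.

\section{Inviscid case}\label{s-euler}

We consider the Cauchy problem
\begin{equation}\label{ee}
u_t+(u\cdot\n)u=-\n p,\qquad \diver u=0,\qquad u(0)=U\in\cH.
\end{equation}
A weak solution is a weakly continuous $\cH$-valued function that solves \eqref{ee} in the sense of distributions. It is \emph{admissible} if $E(u(t))\leq E(U)$ for all $t$.

For $a<1$ and $\sigma>0$ let us denote
$$
X=\cH\cap B^a_{\infty,\infty}\cap B^\sigma_{2,\infty},\qquad \gamma=\frac{2\sigma}{1-a},\qquad \zeta=2\sigma+a.
$$
In the language of the $\beta$-model \cite{frisch}, these fields have exponent $a$ on an active set of dimension $n-2(\sigma-a)$. Every $U\in X$ satisfies $|U_q|_3^3\lesssim\la_q^{-\zeta}$. We say that $U$ \emph{saturates} $X$ if there are $c>0$ and $N$ such that among any $N$ consecutive nonnegative integers there is a $q$ with
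\begin{equation}\label{sat}
|U_q|_3^3\geq c\la_q^{-\zeta}.
\end{equation}

\begin{theorem}\label{t-besov}
Let $U\in X$.
\begin{itemize}
\item[(a)] There is $C$ such that all admissible solutions $u,u'$ of \eqref{ee} satisfy
$$
E(U)-E(u(t))\leq Ct^\gamma,\qquad |u(t)-u'(t)|_2^2\leq Ct^\gamma.
$$
\item[(b)] If $U$ does not saturate $X$, then both left hand sides are $o(t^\gamma)$, uniformly in $u,u'$, along some sequence $t\to0$.
\item[(c)] If $U$ saturates $X$ and $(n-2)\gamma<2$, then there is $c>0$ with the following property. For every continuous $\delta$ with $0\leq\delta(t)\leq c\min\{t,1\}^\gamma$ there are infinitely many weak solutions of \eqref{ee} such that
$$
E(u(t))=E(U)-\delta(t)\quad\text{for all }t\geq0.
$$
Moreover, there are two admissible solutions with $|u(t)-u'(t)|_2^2\geq ct^\gamma$ for all $t\leq1$.
\end{itemize}
\end{theorem}

The Onsager-critical case is $\zeta=1$, or equivalently $\gamma=1$. Let
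$$
S_3(\ell)=\sup_{|y|\leq\ell}|U(\cdot+y)-U|_3^3.
$$

\begin{corollary}\label{c-onsager}
Let $n=2$ or $3$, $2\sigma+a=1$, and $U\in X$. Then \eqref{ee} has a weak solution with
$$
\liminf_{t\to0^+}\frac{E(U)-E(u(t))}{t}>0
\qquad\text{if and only if}\qquad
\liminf_{\ell\to0^+}\frac{S_3(\ell)}{\ell}>0.
$$
\end{corollary}

\begin{proof}
Such a solution is admissible for a short time. So, by (b) and (c), it exists if and only if $U$ saturates $X$. For $Q\geq0$ we have the standard inequalities
$$
|U_Q|_3\lesssim S_3(\la_Q^{-1})^{1/3}\lesssim\sum_{q\geq0}\min\{1,\la_q/\la_Q\}|U_q|_3.
$$
The first one and the monotonicity of $S_3$ show that saturation implies $S_3(\ell)\gtrsim\ell$. If saturation fails, then $\la_q|U_q|_3^3$ is arbitrarily small on arbitrarily long blocks of integers. Taking $Q$ in the middle of such a block we find that $\la_QS_3(\la_Q^{-1})$ is arbitrarily small.
\end{proof}

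The corollary covers $C^{1/3}$, the class $BV\cap L^\infty$ of vortex sheets ($a=0$, $\sigma=1/2$), and all of $B^{5/6}_{2,\infty}(\T^3)$ ($a=-2/3$). When $a=\sigma$, the class $X$ consists of the divergence-free fields in $C^a$. In that case $|U_q|_2^3\leq|U_q|_3^3\lesssim\la_q^{-a}|U_q|_2^2$, so saturation is equivalent to $|U-U_{\leq q}|_2\gtrsim\la_q^{-a}$. This holds for the lacunary planar field of \cite[Section 2]{cs} with any exponent in $(0,1)$.

To treat general data we measure roughness by the distance to fields of bounded vorticity,
$$
d_M(U)=\inf\{|U-z|_2:\ z\in\cH,\ |\curl z|_\infty\leq M\}.
$$
Since $\PP$ preserves the curl, the infimum may as well be taken over all $z\in L^2$ with $|\curl z|_\infty\leq M$. Let
$$
\gamma(U)=\limsup_{M\to\infty}\frac{\log d_M(U)^{-2}}{\log M}\in[0,\infty].
$$
Let $\gamma^*(U)\in[0,\infty]$ be the infimum of those $\beta>0$ for which some weak solution of \eqref{ee} satisfies $E(U)-E(u(t))\geq t^\beta$ for all small $t$.

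\begin{theorem}\label{t-general}
For every $U\in\cH$ we have $\gamma^*(U)\geq\gamma(U)$. Equality holds if $n=2$, or if $n\geq3$ and $(n-2)\gamma(U)<2$.
\end{theorem}

In the rest of this section we prove the upper bounds on the energy loss. We use the local theory in $B^1_{\infty,1}$ due to Pak and Park \cite{pp} (see also \cite[Chapter 7]{bcd}) in the following form, the mean being removed by a Galilean transformation. There is $c_0=c_0(n)>0$ such that every smooth $V\in\cH$ with $[V]\leq c_0/t$ launches a smooth solution $v$ of the Euler equation on $[-t,t]$ with
\begin{equation}\label{lip}
|\n v|_\infty\leq1/t.
\end{equation}

\begin{lemma}\label{l-rel}
With $V$ and $v$ as above, every admissible solution of \eqref{ee} on $[0,t]$ satisfies
$$
|u(t)-v(t)|_2^2\leq8|U-V|_2^2,\qquad E(U)-E(u(t))\leq4|U-V|_2^2.
$$
\end{lemma}

\begin{proof}
This is the usual weak-strong argument. Put $w=u-v$. Testing \eqref{ee} with $v$ we obtain
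$$
|w(s)|_2^2+|U|_2^2-|u(s)|_2^2=|w(0)|_2^2-2\int_0^s\!\int w\otimes w:\n v.
$$
By admissibility, \eqref{lip} and Gr\"onwall's inequality, the right hand side is at most $e^{2s/t}|w(0)|_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-besov}(a),(b)]
We have $[U_{\leq Q}]\lesssim\la_Q^{1-a}$, $[U_{\leq-1}]=0$, and $|U-U_{\leq Q}|_2\lesssim\la_Q^{-\sigma}$. So, for every $t>0$ there is a smooth solution $v^t$ on $[0,t]$ with
\begin{equation}\label{vt}
|\n v^t|_\infty\leq1/t,\qquad|U-v^t(0)|_2\lesssim t^{\gamma/2},
\end{equation}
and Lemma~\ref{l-rel} gives (a).

Suppose that $U$ does not saturate $X$. Given $N$, put $\kappa=2^{-N(1-a)}$. There is $Q\geq N$ such that $|U_q|_3^3\leq\kappa^3\la_q^{-\zeta}$ for $Q<q\leq Q+N$. For these $q$ let $g^q$ be equal to $U_q$ where $|U_q|\leq\kappa\la_q^{-a}$, and to zero elsewhere. Then $|U_q-g^q|_2^2\leq\kappa^2\la_q^{-2\sigma}$. The operators $P_qg=\PP(g_{q-1}+g_q+g_{q+1})$ are uniformly bounded on $L^2$ and $L^\infty$, and $P_qU_q=U_q$. Hence the field $V=U_{\leq Q}+\sum_{q=Q+1}^{Q+N}P_qg^q$ satisfies
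$$
[V]\lesssim\la_Q^{1-a},\qquad|U-V|_2\lesssim(\kappa+2^{-N\sigma})\la_Q^{-\sigma},
$$
uniformly in $N$. We apply Lemma~\ref{l-rel} with $t$ a fixed small multiple of $\la_Q^{a-1}$ and let $N\to\infty$.
\end{proof}

If $z\in\cH$ and $|\curl z|_\infty\leq M$, then for $q\geq0$ and $Q\geq1$,
\begin{equation}\label{z}
|z_q|_\infty\lesssim M/\la_q,\qquad[z_{\leq Q}]\lesssim MQ,\qquad|z-z_{\leq Q}|_2\lesssim M/\la_Q.
\end{equation}
Let $0<\beta<\beta'<\gamma(U)$. For arbitrarily large $M$ there is such a $z$ with $|U-z|_2^2\leq M^{-\beta'}$. We take $V=z_{\leq Q}$ with $\la_Q\sim M^{1+\beta'}$. By Lemma~\ref{l-rel}, at a time $t\sim(M\log M)^{-1}$ every admissible solution has lost at most $CM^{-\beta'}<t^\beta$ of its energy. This proves that $\gamma^*(U)\geq\gamma(U)$.

\section{Construction of dissipative solutions}\label{s-dual}

For a smooth divergence-free field $\f(t,x)$ we call $f=\PP(\f_t+\f\cdot\n\f)$ its residual. By a \emph{test flow} on $[0,T]$ we mean such a field together with a smooth weight $W(t)$ satisfying $W(T)=0$, $h:=-W'>0$, and
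\begin{equation}\label{strain}
\ns\f\geq-\mu I\quad\text{for }t<T,\qquad\text{where }\mu=\frac{h}{2W}.
\end{equation}
Its error is the nondecreasing function
$$
F(t)=|U-\f(0)|_2+\int_0^t|f(s)|_2\,ds.
$$

\begin{proposition}\label{p-dual}
Let $\delta_0$ be a bounded, continuous, nondecreasing function on $[0,\infty)$ that vanishes exactly at $t=0$. Suppose that every test flow with $T\geq1$ satisfies
\begin{equation}\label{hyp}
\int_0^ThF^2\,dt\geq9n\int_0^Th\,\delta_0\,dt.
\end{equation}
Then for every continuous $\delta$ with $0\leq\delta\leq\delta_0/2$ there are infinitely many weak solutions of \eqref{ee} with $E(u(t))=E(U)-\delta(t)$ for all $t\geq0$. There are also two admissible solutions with $|u(t)-u'(t)|_2^2\geq\delta_0(t)/4$ for all $t\geq0$.
\end{proposition}

We will use the subsolution criterion of De Lellis and Sz\'ekelyhidi \cite[Section 3]{ds} in its periodic form \cite[Theorem 2]{w}.

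\begin{lemma}[\cite{ds,w}]\label{l-ds}
Let $v\in C_w([0,\infty);\cH)$ and a symmetric matrix field $R$ be smooth for $t>0$ and satisfy there
$$
v_t+\PP\diver R=0,\qquad R>v\otimes v.
$$
Let $\bar e\geq\frac12\tr R$ be continuous on $(0,\infty)\times\T^n$, and bounded and continuous as a map $[0,\infty)\to L^1$. Then there are infinitely many weak solutions of the Euler equation with $u(0)=v(0)$ and $\frac12|u(t,x)|^2=\bar e(t,x)$ for every $t>0$ and almost every $x$.
\end{lemma}

In those papers the hypothesis reads $\frac n2\la_{\max}(v\otimes v-\mathring R)<\bar e$, where $\mathring R$ is the traceless part of $R$. It follows from the two inequalities above.

\begin{proof}[Proof of Proposition~\ref{p-dual}]
\emph{Step 1: a positive functional.} Fix $T\geq1$ and put $e(t)=E(U)-\delta_0(t)$. Consider quadruples $(\psi,\pi,h,b)$ on $[0,T]\times\T^n$, where $\psi$ is a smooth divergence-free field with $\psi(T)=0$, the functions $\pi(t,x)$ and $h(t)$ are smooth, and $b(t,x)$ is continuous. To each of them we associate
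$$
A=hI+2\ns\psi,\qquad g=\psi_t+\n\pi,\qquad
\cA=\begin{pmatrix}A&g\\ g^T&b\end{pmatrix},
$$
and the number
$$
L=2\int_0^The\,dt-2(U,\psi(0))+\int_0^T\!\!\int b.
$$
We claim that $L\geq0$ whenever $\cA$ is everywhere positive definite.

In that case $h=\frac1n\tr A>0$ and $A\leq nhI$. Put $W(t)=\int_t^Th$ and $\f=\psi/W$. The field $\f$ is smooth up to $T$ because $W$ has a simple zero there. Since $A>0$, the pair $(\f,W)$ is a test flow. Let $r=g+A\f$. From $2(\ns\f)\f=\f\cdot\n\f+\frac12\n|\f|^2$ we obtain
$$
\PP r=Wf,\qquad\int(2g\cdot\f+\f\cdot A\f)\,dx=\frac{d}{dt}\big(W|\f|_2^2\big).
$$
Positivity of $\cA$ gives
$$
b\geq g\cdot A^{-1}g=r\cdot A^{-1}r-2g\cdot\f-\f\cdot A\f.
$$
Integrating and using $A^{-1}\geq(nh)^{-1}I$ we arrive at
\begin{equation}\label{L}
L\geq W(0)|U-\f(0)|_2^2+\frac1n\int_0^T\frac{W^2}{h}|f|_2^2\,dt-2\int_0^Th\,\delta_0\,dt.
\end{equation}
For $F_1(t)=\int_0^t|f|_2$, integration by parts gives $\int hF_1^2=2\int WF_1|f|_2$, whence Hardy's inequality $\int hF_1^2\leq4\int W^2h^{-1}|f|_2^2$. By the triangle and Cauchy-Schwarz inequalities,
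$$
\int_0^ThF^2\,dt\leq(1+4n)\Big(W(0)|U-\f(0)|_2^2+\frac1n\int_0^T\frac{W^2}{h}|f|_2^2\,dt\Big).
$$
As $9n\geq2(1+4n)$, the claim follows from \eqref{hyp} and \eqref{L}.

\emph{Step 2: a rough subsolution.} The quadruple $(0,0,1,1)$ produces the identity matrix. Adding small multiples of it we see that $\cA\geq0$ implies $L\geq0$. Thus $L$ is a linear function of $\cA$ alone, and $L(\cA)\leq L(I)\max_{t,x}\la_{\max}(\cA)$. By the Hahn-Banach theorem $L$ extends with this bound to all continuous symmetric matrix fields. The extension is positive, so it is given by a positive semidefinite matrix measure
$$
\begin{pmatrix}\Sigma&w\\ w^T&m\end{pmatrix}.
$$
Varying $b$, $\pi$, $h$ and $\psi$ separately we find that $m=dx\,dt$, that $\diver w=0$, that the time marginal of $\tr\Sigma$ is $2e(t)\,dt$, and that
\begin{equation}\label{sub}
\int\psi_t\cdot dw+\int\n\psi:d\Sigma=-(U,\psi(0)).
\end{equation}
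On bounded time intervals the masses are bounded independently of $T$. Passing to a weak-$*$ limit as $T\to\infty$ we obtain measures on $[0,\infty)\times\T^n$ with the same properties, for compactly supported $\psi$.

Positivity implies that $2|w|\leq m+\tr\Sigma$. It also implies, for continuous $\xi$ supported over a time interval $J$, that
$$
\Big|\int\xi\cdot dw\Big|^2\leq\tr\Sigma(J\times\T^n)\int|\xi|^2\,dm\leq|J|\,|U|_2^2\int|\xi|^2\,dm.
$$
So $w$ is a function and $|w(t)|_2\leq|U|_2$. By \eqref{sub} it has a weakly continuous representative with $w(0)=U$.

\emph{Step 3: smoothing.} We mollify at a scale that vanishes at $t=0$, so as to keep the datum. Let $\rho(s,y)$ be a smooth probability density compactly supported in $\{0<s<1,\ |y|<1\}$. Let $\ell$ be smooth on $(0,\infty)$ with $\ell(0^+)=0$ and $0<\ell'\leq\kappa\delta_0$, where $\kappa$ is small. For a measure $G$ put
$$
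\langle G\rangle(t,x)=\int\rho(s,y)\,G\big(t+\ell(t)s,x+\ell(t)y\big)\,ds\,dy.
$$
This is a smooth function for $t>0$. Factors of $s$ and $y$ inside the brackets are understood to multiply $\rho$. Let $v=\langle w\rangle$. Since $y\cdot\n w=\diver(w\otimes y+y\otimes w)$, the chain rule and \eqref{sub} give
$$
v_t+\PP\diver\big(\langle\Sigma\rangle+\ell'\Theta\big)=0,\qquad\Theta=\langle s\Sigma-w\otimes y-y\otimes w\rangle.
$$
By positivity, $\langle\Sigma\rangle\geq v\otimes v$ and $-2\theta I\leq\Theta\leq2\theta I$, where $\theta=1+\tr\langle\Sigma\rangle$. Therefore
$$
R=\langle\Sigma\rangle+\ell'(\Theta+3\theta I)
$$
satisfies $v_t+\PP\diver R=0$ and $R>v\otimes v$. As $e$ is nonincreasing, for small $\kappa$ we have
\begin{equation}\label{trR}
\frac12\int\tr R\,dx\leq e(t)+\frac{5n}{2}\ell'(t)\big(1+|U|_2^2\big)\leq E(U)-\frac{\delta_0(t)}{2}.
\end{equation}
Moreover, $v(t)\rightharpoonup U$ as $t\to0$ and $|v(t)|_2\leq|U|_2$, so the convergence is strong.

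\emph{Step 4: weak solutions.} Let $\bar e\geq\frac12\tr R$ be any continuous function on $(0,\infty)\times\T^n$ with $\int\bar e\,dx\leq E(U)$. Then $\bar e-\frac12|v|^2$ is nonnegative and its integral tends to zero as $t\to0$. Hence $\bar e(t)\to\frac12|U|^2$ in $L^1$, and Lemma~\ref{l-ds} applies. By \eqref{trR} we can arrange $\int\bar e\,dx=E(U)-\delta(t)$ by adding a nonnegative function of time to $\frac12\tr R$. This proves the first assertion.

For the second, choose a continuous function $\eta(t,x)\geq0$, $t>0$, with $\int\eta\,dx=1$, supported at time $t$ in a ball $D_t$ so small that $\int_{D_t}\tr R\,dx\leq\delta_0(t)/4$. Let $u$ and $u'$ correspond to $\bar e=\frac12\tr R$ and $\bar e=\frac12(\tr R+\delta_0\eta)$. Their norms in $L^2(D_t)$ are at most $\frac12\sqrt{\delta_0}$ and at least $\sqrt{\delta_0}$, respectively.
\end{proof}

\section{Lower bounds}\label{s-lower}

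It remains to verify \eqref{hyp} for rough data. We first reduce it to an alternative on individual time scales.

\begin{lemma}\label{l-sum}
Let $1>t_1>t_2>\dots>0$ and $0<\e_{j+1}\leq\e_j/2$. Suppose that every test flow with $T\geq1$ satisfies, for every $j$,
\begin{equation}\label{alt}
F(t_j)^2\geq\e_j\qquad\text{or}\qquad W(t_{j+1})\e_{j+1}\geq2W(t_j)\e_j.
\end{equation}
Then \eqref{hyp} holds whenever $36n\,\delta_0(t)\leq\sum_{j:\,t_j\leq t}\e_j$ for all $t$.
\end{lemma}

\begin{proof}
The numbers $G_j=W(t_j)\e_j$ are summable. Let $J$ be the set of indices for which the first alternative holds. Then $\sum G_j\leq\sum_JG_j+\frac12\sum G_{j+1}$, so $\sum G_j\leq2\sum_JG_j$. Since $F$ is nondecreasing and the $\e_j$ decay geometrically, $\sum_{j\in J,\,t_j\leq t}\e_j\leq2F(t)^2$. Using $W(t_j)=\int_{t_j}^Th$ we conclude that
$$
\int_0^Th\sum_{t_j\leq t}\e_j\,dt=\sum_jG_j\leq2\sum_{j\in J}G_j\leq4\int_0^ThF^2\,dt.\qedhere
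$$
\end{proof}

If the second alternative fails, then by \eqref{strain} the strain of $\f$ is under control between $t_{j+1}$ and $t_j$. Bounded strain does not imply bounded vorticity, but it does so up to an exponentially small \emph{relative} error. The proof is a variant of Lipschitz truncation (cf.\ \cite{af}).

\begin{lemma}\label{l-trunc}
There is $C=C(n)$ such that for every smooth $w\in\cH$ with $|\ns w|_\infty\leq M$, $M>0$, and every integer $k\geq1$,
$$
d_{CkM}(w)\leq C2^{-k}|w|_2.
$$
\end{lemma}

\begin{proof}
We may assume that $w\neq0$. Since $\Delta w=2\diver\ns w$, we have $\la_q|w_q|_\infty+|\n w_q|_\infty\lesssim M$ for $q\geq0$. Let $w^*$ be the Hardy-Littlewood maximal function of $|w|$. The decay of the Littlewood-Paley kernels gives
$$
|\n w_{\leq p}(x')|\lesssim\la_pw^*(x)\qquad\text{if }|x'-x|\leq\la_p^{-1}.
$$
Fix $x\neq y$. Let $q$ and $p$ be the largest nonnegative integers with $\la_q|x-y|\leq1$ and $\la_pw^*(x)\leq M$, respectively, or $-1$ when there is no such integer. In all cases $\la_q^{-1}\leq2|x-y|$ and $M\la_p^{-1}\leq2w^*(x)$.

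On the segment from $x$ to $y$ we have $|\n w_{\leq\min\{p,q\}}|\lesssim M$. Hence $|\n w_{\leq m}|\lesssim kM$ there, where $m=\min\{q,p+k\}$. Also $|w-w_{\leq m}|_\infty\lesssim M/\la_m$. It follows that
$$
|w(x)-w(y)|\leq CkM|x-y|+C2^{-k}w^*(x).
$$
For each component put $g^i(x)=\inf_y\{w^i(y)+CkM|x-y|\}$. Then $g^i$ has Lipschitz constant at most $CkM$, and $0\leq w^i-g^i\leq C2^{-k}w^*$. The maximal theorem finishes the proof.
\end{proof}

Next we carry a vorticity bound backward in time.

\begin{lemma}\label{l-kelvin}
Let $\f$ be a smooth divergence-free field on $[\tau,s]$ with residual $f$. Suppose that $\ns\f\geq-\mu(t)I$ and $\exp\int_\tau^s\mu\leq K$. Then for every $M$,
$$
d_{K^{n-2}M}(\f(\tau))\leq K^{n-1}\Big(d_M(\f(s))+\int_\tau^s|f|_2\,dt\Big).
$$
\end{lemma}

\begin{proof}
Let $\Phi_t$ be the flow of $\f$ with $\Phi_\tau=\mathrm{id}$. Note that $\mu\geq0$, since $\ns\f$ is traceless. The singular values of $D\Phi_t$ are at least $1/K$ and their product is $1$. So the largest one is at most $K^{n-1}$, and the product of any two is at most $K^{n-2}$. The pull-back $\Phi_t^*z=D\Phi_t^T(z\circ\Phi_t)$ satisfies $\curl\Phi_t^*z=D\Phi_t^T((\curl z)\circ\Phi_t)D\Phi_t$. Consequently,
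$$
|\Phi_t^*z|_2\leq K^{n-1}|z|_2,\qquad|\curl\Phi_t^*z|_\infty\leq K^{n-2}|\curl z|_\infty.
$$
Since $\p_t(\Phi_t^*\f)-\Phi_t^*f$ is a gradient, we have Weber's form of the circulation theorem,
$$
\f(\tau)=\PP\Phi_s^*\f(s)-\int_\tau^s\PP\Phi_t^*f(t)\,dt.
$$
Given a competitor $z$ for $d_M(\f(s))$, we use $\PP\Phi_s^*z$ as a competitor for $\f(\tau)$.
\end{proof}

\begin{lemma}\label{l-sat}
If $U$ saturates $X$, then $d_M(U)\gtrsim M^{-\gamma/2}$ for $M\geq1$.
\end{lemma}

\begin{proof}
Let $z\in\cH$ and $|\curl z|_\infty\leq M$. Splitting the torus according to whether $|U_q|\leq2|z_q|_\infty$ or not, and using \eqref{z}, we get
\begin{align*}
|U_q|_3^3&\leq2|z_q|_\infty|U_q|_2^2+4|U_q|_\infty|U_q-z_q|_2^2\\
&\lesssim\la_q^{-\zeta}\big(M\la_q^{a-1}+\la_q^{2\sigma}|U-z|_2^2\big).
\end{align*}
By saturation there is a $q$ satisfying \eqref{sat} for which $\la_q^{1-a}$ is comparable to a large fixed multiple of $M$. The first term is then absorbed, and $|U-z|_2\gtrsim\la_q^{-\sigma}\sim M^{-\gamma/2}$.
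\end{proof}

We also record the usual stability estimate. If $v$ is a smooth solution of the Euler equation on $[0,t]$ obeying \eqref{lip}, and $\f$ has residual $f$, then
\begin{equation}\label{stab}
|\f(s)-v(s)|_2\leq3\Big(|\f(s')-v(s')|_2+\int_0^t|f|_2\Big)\qquad\text{for }s,s'\in[0,t].
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t-besov}(c)]
Let $\Lambda$ be large and put
$$
t_j=\Lambda^{-j},\qquad\e_j=\Lambda^{-n\gamma}t_j^\gamma.
$$
The constants below do not depend on $\Lambda$, on $j$, or on the test flow. Suppose that \eqref{alt} fails for some $j$, and write $t=t_j$, $\tau=t/\Lambda$. Then
\begin{equation}\label{fail}
F(t)<\Lambda^{-n\gamma/2}t^{\gamma/2},\qquad\exp\int_\tau^t\mu=\Big(\frac{W(\tau)}{W(t)}\Big)^{1/2}\leq K:=2\Lambda^{\gamma/2}.
\end{equation}
We will show that $U$ is too close to a field of bounded vorticity.

There is $s\in[t/2,t]$ with $\mu(s)\leq2t^{-1}\log K$. Since $\ns\f$ is traceless, \eqref{strain} gives $|\ns\f(s)|_\infty\lesssim t^{-1}\log\Lambda$. By \eqref{vt}, \eqref{stab} and \eqref{fail}, the field $w=\f(s)-v^t(s)$ satisfies
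$$
|\ns w|_\infty\lesssim t^{-1}\log\Lambda,\qquad|w|_2\lesssim t^{\gamma/2}.
$$
We apply Lemma~\ref{l-trunc} to $w$ with $2^k\sim\Lambda^{n\gamma/2}$, and add back $v^t(s)$, whose curl is at most $2/t$. This gives
$$
d_{M_1}(\f(s))\lesssim\Lambda^{-n\gamma/2}t^{\gamma/2},\qquad M_1=Ct^{-1}\log^2\Lambda.
$$
Lemma~\ref{l-kelvin} on $[\tau,s]$ and \eqref{fail} now yield
$$
d_{K^{n-2}M_1}(\f(\tau))\lesssim K^{n-1}\Lambda^{-n\gamma/2}t^{\gamma/2}\lesssim\tau^{\gamma/2}.
$$

On $[0,\tau]$ we have no control of $\mu$, so we switch to the solution $v^\tau$. By \eqref{vt}, \eqref{stab} and \eqref{fail} we have $|\f(\tau)-v^\tau(\tau)|_2\lesssim\tau^{\gamma/2}$. Lemma~\ref{l-kelvin} applies to $v^\tau$ on $[0,\tau]$ with $3$ in place of $K$. Using \eqref{vt} once more we obtain
$$
d_M(U)\lesssim\tau^{\gamma/2},\qquad M=(3K)^{n-2}M_1.
$$
By Lemma~\ref{l-sat} this forces $M\tau\gtrsim1$. On the other hand,
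$$
M\tau\lesssim\Lambda^{(n-2)\gamma/2-1}\log^2\Lambda.
$$
Since $(n-2)\gamma<2$, this is a contradiction once $\Lambda$ is large enough.

Thus \eqref{alt} holds. As $\sum_{t_j\leq t}\e_j\geq\Lambda^{-(n+1)\gamma}\min\{t,1\}^\gamma$, Lemma~\ref{l-sum} and Proposition~\ref{p-dual} apply with $\delta_0$ a multiple of $\min\{t,1\}^\gamma$.
\end{proof}

For a general datum the solutions $v^t$ are not available. We can do without them at the price of longer steps in time.

\begin{proof}[Proof of Theorem~\ref{t-general}]
In view of Section~\ref{s-euler} we only need to show that $\gamma^*(U)\leq\gamma(U)$, and we may assume that $\gamma(U)$ is finite. Take $\gamma(U)<\alpha<\beta$ with $(n-2)\beta<2$. Then $d_M(U)^2\geq M^{-\alpha}$ for large $M$. Let $\theta>0$ be so small that
\begin{equation}\label{theta}
\alpha(1+\theta)<\beta(1-(n-1)\theta).
\end{equation}
Put $t_{j+1}=t_j^{1+\theta}$ and $\e_j=t_j^\beta$, with $t_1$ small. Suppose that \eqref{alt} fails, and write $t=t_j$, $\tau=t^{1+\theta}$. Then $F(t)<t^{\beta/2}$ and $\exp\int_\tau^t\mu\leq K:=2t^{-\theta\beta/2}$.

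As before, $|\ns\f(s)|_\infty\lesssim t^{-1}|\log t|$ for some $s\in[t/2,t]$. Also $|\f(s)|_2\leq|U|_2+F(t)\lesssim1$. We apply Lemma~\ref{l-trunc} to $\f(s)$ itself with $2^k\sim t^{-\beta/2}$, and then Lemma~\ref{l-kelvin}. This produces $z\in\cH$ with
$$
|\curl z|_\infty\lesssim K^{n-2}t^{-1}|\log t|^2,\qquad|\f(\tau)-z|_2\lesssim K^{n-1}t^{\beta/2}.
$$
By \eqref{z} there is $Q\lesssim|\log t|$ such that $V=z_{\leq Q}$ satisfies $|z-V|_2\leq t^{\beta/2}$ and
$$
\tau[V]\lesssim t^{\theta(1-(n-2)\beta/2)}|\log t|^3.
$$
If $t_1$ is small, then $[V]\leq c_0/\tau$. So there is a smooth solution $v$ on $[0,\tau]$ with $v(\tau)=V$ and $|\n v|_\infty\leq1/\tau$. By \eqref{stab},
$$
(\tau/2)^{\alpha}\leq d_{2/\tau}(U)^2\leq|U-v(0)|_2^2\lesssim t^{\beta(1-(n-1)\theta)}.
$$
For small $t_1$ this contradicts \eqref{theta}.

Thus \eqref{alt} holds, and $\sum_{t_j\leq t}\e_j\geq\min\{t,t_1\}^{\beta(1+\theta)}$. Lemma~\ref{l-sum} and Proposition~\ref{p-dual} give $\gamma^*(U)\leq\beta(1+\theta)$. It remains to let $\theta\to0$ and $\beta\to\gamma(U)$.
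\end{proof}

\section{Viscous case}

We now consider the Navier-Stokes equation on $\T^3$,
\begin{equation}\label{nse}
u_t+(u\cdot\n)u=\nu\Delta u-\n p,\qquad\diver u=0.
\end{equation}
As before, a weak solution is a weakly continuous $\cH$-valued distributional solution. We assume neither finite dissipation nor an energy inequality.

\begin{theorem}\label{t-nse}
For every $\sigma>0$ there is $c=c(\sigma)>0$ with the following property. Let $u$ be a weak solution of \eqref{nse} on an open interval, and suppose that $E(u(t))$ is differentiable at a point $t_0$. If $U=u(t_0)$ belongs to $H^\sigma$ and
\begin{equation}\label{small}
\limsup_{q\to\infty}\la_q^{-1}|U_q|_\infty<c\nu,
\end{equation}
then $U\in H^1$ and $\frac{d}{dt}E(u(t))\big|_{t=t_0}=-\nu|\n U|_2^2$.
\end{theorem}

\begin{proof}
We may assume that $\nu=1$, $t_0=0$, $\sigma<1$ and $c\leq1$. Choose $D$ such that $\big||u(t)|_2^2-|U|_2^2\big|\leq D|t|$ for small $|t|$. The idea is that the low modes must have had more energy shortly before $t=0$, while the total energy leaves no room for it unless $U\in H^1$.

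For a large real $\la$ put $m(k)=\chi(k/2\la)$, $\hat V=m\hat U$, and
$$
N(\la)=\sum_k\min\{1,|k|^2/\la^2\}|\hat U(k)|^2,\qquad G(\la)=\sum_{|k|\leq\la}|k|^2|\hat U(k)|^2.
$$
With absolute constants, and using \eqref{small} in the second line,
\begin{gather*}
|U-V|_2^2+\la^{-2}|\n V|_2^2+\la^{-4}|\Delta V|_2^2\lesssim N,\\
\la^{-1}|V|_\infty+\la^{-2}|\n V|_\infty\lesssim c.
\end{gather*}
Let $w=u-V$. Testing \eqref{nse} with $V$ we obtain
\begin{equation}\label{w}
|w(t)|_2^2=|w(0)|_2^2+|u(t)|_2^2-|U|_2^2-2\int_0^tJ\,ds,
\end{equation}
where
\begin{equation}\label{J}
J=-|\n V|_2^2+(w,\Delta V+V\cdot\n V)+\int w\otimes w:\n V.
\end{equation}
Thus $|J|\lesssim\la^2(N+|w|_2^2)$. Put $T=(\sigma\la^2)^{-1}$. Gr\"onwall's inequality gives
\begin{equation}\label{wb}
|w(t)|_2^2\leq C_\sigma(N+D\la^{-2})\qquad\text{for }|t|\leq T.
\end{equation}

Next we test \eqref{nse} on $[-T,0]$ with the solution $\psi$ of $\psi_t+\Delta\psi=0$ given by $\hat\psi(t)=e^{(2T+t)|k|^2}\hat V$. It satisfies
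$$
|\n\psi|_\infty\leq C_\sigma c\la^2,\qquad|\psi-V|_2^2+\la^{-2}|\n\psi|_2^2\leq C_\sigma N.
$$
Since $(V\cdot\n V,V)=0$, we can write
$$
\int u\otimes u:\n\psi=\int(w\otimes w+w\otimes V+V\otimes w):\n\psi-(V\cdot\n V,\psi-V).
$$
By \eqref{wb} this is at most $C_\sigma c\la^2(N+D\la^{-2})$ in absolute value. Hence
\begin{align*}
|U|_2^2+DT&\geq|u(-T)|_2^2\geq2(u(-T),\psi(-T))-|\psi(-T)|_2^2\\
&\geq\sum_k(2m-m^2)e^{2T|k|^2}|\hat U(k)|^2-C_\sigma c(N+D\la^{-2}).
\end{align*}
Keeping only $|k|\leq\la$, we see that the sum is at least $|U|_2^2-N+2TG$. We now fix $c$ so that $C_\sigma c\leq1$. Then $2TG\leq2N+C\la^{-2}$, where from now on $C$ may depend on $u$. Since $N'=-2\la^{-3}G$ almost everywhere, this reads
$$
-(\la^{2\sigma}N)'\leq C\la^{2\sigma-3}.
$$
As $U\in H^\sigma$, we have $\la^{2\sigma}N\to0$ at infinity. Integrating from $\la$ to $\infty$ we get $N\leq C\la^{-2}$. So $G$ is bounded and $U\in H^1$.

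It follows that $\la|w(0)|_2\to0$, and that $|J|\leq C$ on $[-T,T]$. Fix $0<\kappa<1$ and let $t=\kappa\la^{-2}$. By \eqref{w}, $|w|_2^2\leq C\kappa\la^{-2}$ on $[-t,t]$ for large $\la$. Then \eqref{J} shows that $\big|J+|\n V|_2^2\big|\leq C\sqrt\kappa$ on this interval. The left hand side of \eqref{w} is nonnegative at the times $\pm t$. Dividing by $2t$ and letting $\la\to\infty$ we obtain
$$
\pm\Big(\frac{d}{dt}E(u(t))\Big|_{t=0}+|\n U|_2^2\Big)\geq-C\sqrt\kappa.
$$
Letting $\kappa\to0$ completes the proof.
\end{proof}

Both hypotheses on $U$ hold if $U\in H^{1/2}$. In particular, a solution with a prescribed smooth energy profile, as in \cite{bv}, does not belong to $H^{1/2}$ at any interior time at which the derivative of the profile is positive.

\begin{corollary}\label{c-leray}
Let $u$ be a weak solution of \eqref{nse} on $[0,T)$ whose energy is non-increasing. The following are equivalent.
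\begin{itemize}
\item[(i)] For almost every $t$ we have $u(t)\in\bigcup_{\sigma>0}H^\sigma$ and $\la_q^{-1}|u_q(t)|_\infty\to0$ as $q\to\infty$.
\item[(ii)] $u\in L^2(0,T;H^1)$, and for all $0\leq s<t<T$,
$$
E(u(t))+\nu\int_s^t|\n u|_2^2\,d\tau\leq E(u(s)).
$$
\end{itemize}
\end{corollary}

\begin{proof}
Bernstein's inequality shows that (ii) implies (i). Conversely, a non-increasing function is differentiable almost everywhere, and its decrease over an interval is at least the integral of minus its derivative. Under (i), Theorem~\ref{t-nse} identifies this derivative as $-\nu|\n u|_2^2$ almost everywhere.
\end{proof}

Some assumption on the energy is needed here. The solutions of \cite{bcv} are smooth at almost every time and have continuous energy, yet they need not be Leray-Hopf solutions.

\begin{thebibliography}{99}

\bibitem{af} E. Acerbi and N. Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Ration. Mech. Anal. \textbf{86} (1984).

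\bibitem{bcd} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier analysis and nonlinear partial differential equations}, Springer, 2011.

\bibitem{bl} J. Bourgain and D. Li, \emph{Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces}, Invent. Math. \textbf{201} (2015).

\bibitem{brenier} Y. Brenier, \emph{The initial value problem for the Euler equations of incompressible fluids viewed as a concave maximization problem}, Comm. Math. Phys. \textbf{364} (2018).

\bibitem{bcv} T. Buckmaster, M. Colombo and V. Vicol, \emph{Wild solutions of the Navier-Stokes equations whose singular sets in time have Hausdorff dimension strictly less than 1}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem{bdsv} T. Buckmaster, C. De Lellis, L. Sz\'ekelyhidi Jr. and V. Vicol, \emph{Onsager's conjecture for admissible weak solutions}, Comm. Pure Appl. Math. \textbf{72} (2019).

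\bibitem{bv} T. Buckmaster and V. Vicol, \emph{Nonuniqueness of weak solutions to the Navier-Stokes equation}, Ann. of Math. \textbf{189} (2019).

\bibitem{ccfs} A. Cheskidov, P. Constantin, S. Friedlander and R. Shvydkoy, \emph{Energy conservation and Onsager's conjecture for the Euler equations}, Nonlinearity \textbf{21} (2008).

\bibitem{cs} A. Cheskidov and R. Shvydkoy, \emph{Ill-posedness of basic equations of fluid dynamics in Besov spaces}, Proc. Amer. Math. Soc. \textbf{138} (2010).

\bibitem{cs-reg} A. Cheskidov and R. Shvydkoy, \emph{The regularity of weak solutions of the 3D Navier-Stokes equations in $B^{-1}_{\infty,\infty}$}, Arch. Ration. Mech. Anal. \textbf{195} (2010).

\bibitem{czz} A. Cheskidov, Z. Zeng and D. Zhang, \emph{Admissible solutions of the Euler equations}, arXiv:2610.22491.

\bibitem{cet} P. Constantin, W. E and E. S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. \textbf{165} (1994).

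\bibitem{drs} S. Daneri, E. Runa and L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness for the Euler equations up to Onsager's critical exponent}, arXiv:2004.00391.

\bibitem{ds} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. \textbf{195} (2010); arXiv:0712.3288.

\bibitem{frisch} U. Frisch, \emph{Turbulence. The legacy of A. N. Kolmogorov}, Cambridge University Press, 1995.

\bibitem{galdi} G. P. Galdi, \emph{On the energy equality for distributional solutions to Navier-Stokes equations}, arXiv:1710.05725.

\bibitem{ghm} F. Gancedo, A. Hidalgo-Torn\'e and F. Mengual, \emph{Dissipative Euler flows originating from circular vortex filaments}, arXiv:2404.04250.

\bibitem{isett} P. Isett, \emph{A proof of Onsager's conjecture}, Ann. of Math. \textbf{188} (2018).

\bibitem{lorenz} E. N. Lorenz, \emph{The predictability of a flow which possesses many scales of motion}, Tellus \textbf{21} (1969).

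\bibitem{mengual} F. Mengual, \emph{Non-uniqueness of admissible solutions for the 2D Euler equation with $L^p$ vortex data}, Comm. Math. Phys. \textbf{405} (2024).

\bibitem{ms} F. Mengual and L. Sz\'ekelyhidi Jr., \emph{Dissipative Euler flows for vortex sheet initial data without distinguished sign}, Comm. Pure Appl. Math. \textbf{76} (2023).

\bibitem{pp} H. C. Pak and Y. J. Park, \emph{Existence of solution for the Euler equations in a critical Besov space $B^1_{\infty,1}(\R^n)$}, Comm. Partial Differential Equations \textbf{29} (2004).

\bibitem{sz} L. Sz\'ekelyhidi Jr., \emph{Weak solutions to the incompressible Euler equations with vortex sheet initial data}, C. R. Math. Acad. Sci. Paris \textbf{349} (2011).

\bibitem{sw} L. Sz\'ekelyhidi Jr. and E. Wiedemann, \emph{Young measures generated by ideal incompressible fluid flows}, Arch. Ration. Mech. Anal. \textbf{206} (2012).

\bibitem{w} E. Wiedemann, \emph{Existence of weak solutions for the incompressible Euler equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{28} (2011); arXiv:1102.3614.

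\bibitem{converse} \emph{A converse to the relative energy inequality for incompressible Euler flows}, preprint, arXiv:2612.45491.

\bibitem{exist} \emph{Global existence of admissible weak solutions for the incompressible Euler equations}, preprint, arXiv:2612.15427.

\end{thebibliography}

\end{document}
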